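\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{fact}[defn]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Orb}{\mathcal{R}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Int}{int}

\title{Finite monodromy orbits and a non-abelian Noether--Lefschetz theorem}
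\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the finite orbits of the monodromy action on representations of the fundamental group of a sufficiently ample curve in an arbitrary smooth quasi-projective surface. A representation of rank $r$ has a finite orbit exactly when it comes from the surface up to a finite normal subgroup of its image. The required ampleness is explicit and depends only on $r$. In particular, on a very general such curve, every rank $r$ local system of geometric origin comes from the surface in this sense.

The proof restricts the orbit to Milnor fibres of growing multiplicity. Its base case is Landesman--Litt's theorem on canonical representations, which we extend to framed mapping class groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results and overview}
Our aim is to decide which local systems on a curve inside an algebraic surface survive, up to finite ambiguity, when the curve moves in its linear system. Let $S$ be a smooth connected complex projective surface, let $D\subset S$ be a reduced divisor (possibly empty), and put $S^\circ=S\setminus D$. Let $L$ be a very ample line bundle, let $C\in|L|$ be a smooth curve transverse to $D$, and put $C^\circ=C\setminus D$. Moving $C$ among such curves defines the \emph{monodromy group} $\Gamma$, a group of mapping classes of $C^\circ$. It preserves the kernel
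\[
K=\ker\big(\pi_1C^\circ\twoheadrightarrow\pi_1S^\circ\big).
\]

When $D$ is empty, Lefschetz theory shows that a class in $H^1(C,\C)$ has a finite $\Gamma$-orbit if and only if it comes from $S$. The same statement one dimension higher is the topological core of the Noether--Lefschetz theorem. The non-abelian problem is to find the finite orbits of $\Gamma$ on conjugacy classes of representations $\pi_1C^\circ\to\GL_r\C$. We solve it in every rank and on every surface, once $L$ is ample enough.

\begin{thmx}[Theorem~\ref{thm:main}]\label{intro:main}
For every $r\geq1$ there is an explicit integer $N(r)$, independent of $S$ and $D$, with the following property. If $L$ is $N(r)$-jet ample, then the conjugacy class of a representation $\rho\colon\pi_1C^\circ\to\GL_r\C$ has a finite $\Gamma$-orbit if and only if $\rho(K)$ is finite.
\end{thmx}

The hypothesis holds, for instance, when $L$ is the $d$th power of a very ample line bundle and $d\geq N(r)$. The number $N(r)$ is given in~\eqref{eq:constants}. We don't assume that $\rho$ is semisimple, and there is no condition at the punctures. Some dependence on $r$ is unavoidable (Example~\ref{ex:large-rank}).

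As in the abelian case, the result has consequences for very general curves.

\begin{thmx}[Theorem~\ref{thm:very-general}]\label{intro:very-general}
Let $L$ be $N(r)$-jet ample and let $C\in|L|$ be very general.
\begin{enumerate}
\item Every local system of geometric origin and of rank at most $r$ on $C^\circ$ has finite monodromy on $K$.
\item If $\pi_1S^\circ$ is finite, then every abelian scheme over $C^\circ$ of relative dimension at most $r/2$ is isotrivial.
\item If $D$ is empty, $2n\leq r$ and $l\geq3$, then every morphism from $C$ to the Siegel modular variety $\mathcal{A}_n[l]$ of level $l$ extends to $S$.
\end{enumerate}
\end{thmx}

On the way, we classify the finite orbits of framed mapping class groups in small rank. These groups have infinite index in the full mapping class group.

\begin{thmx}[Theorem~\ref{thm:framed}]\label{intro:framed}
Let $F$ be a compact oriented surface with one boundary component and of genus at least $2r^2+1$, and let $\varphi$ be a framing of $F$. If the conjugacy class of $\rho\colon\pi_1F\to\GL_r\C$ has a finite orbit under the stabilizer of $\varphi$, then $\rho$ has finite image.
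\end{thmx}

\subsection{Ideas of the proofs}
We borrow the strategy of Bronstein--Maret's proof of Tykhyy's Conjecture~\cite{BM}. A finite orbit stays finite on every subsurface whose mapping classes are available. One picks subsurfaces on which finite orbits are understood, and then compares the restrictions along a chain of such subsurfaces. In~\cite{BM}, the subsurfaces are $4$-holed spheres, the input is Lisovyy--Tykhyy's list~\cite{LT}, and the comparison uses an increasing sequence of rotation angles. Here the subsurfaces are Milnor fibres, the input is a theorem of Landesman--Litt~\cite{LL}, and the comparison uses an increasing sequence of finite groups.

By work of Portilla Cuadrado--Salter~\cite{PCS}, the mapping classes available on a Milnor fibre are those that preserve a framing. So~\cite{LL} doesn't apply directly, and the first step is Theorem~\ref{intro:framed}. As in~\cite{BM}, we iterate twists to force curves to have finite order. The twist we need changes the framing, so we balance it with twists along the other two boundary curves of a pair of pants (Lemma~\ref{lem:central}).

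We then know that $\rho$ has finite image on every Milnor fibre of bounded multiplicity. Finite groups can generate an infinite one, so a second step is needed. We choose a Milnor fibre on which the image is as large as possible. The image can't grow when this fibre is enlarged, so all short paths from it to a nearby point $y$ carry the same information. On the other hand, $y$ can be pushed around any loop that avoids the fibre and is trivial in $S^\circ$, by moving the curve in a pencil along which short paths always exist (Proposition~\ref{prop:push}). This bounds $\rho$ on such loops. A second copy of the same finite group, placed outside the fibre (Lemma~\ref{lem:duplicate}), shows that the group is normal.

\subsection{Motivations and related works}

\subsubsection{Finite mapping class group orbits}
For the family of all curves of a given type, finite orbits correspond to algebraic solutions of isomonodromy equations. In rank two, they are described in~\cite{LT,LLL,BM} for genus zero and in~\cite{BGMW} for positive genus. Fixed points with values in $\mathrm{PU}(2,1)$ are studied in~\cite{BLM}. Landesman--Litt proved that finite orbits of rank $r$ have finite image in genus at least $r^2$, and deduced restrictions on local systems of geometric origin~\cite{LL}. We pass from Theorem~\ref{intro:main} to Theorem~\ref{intro:very-general} in the same way. Litt's survey~\cite{Litt} raises the question of finite orbits for arbitrary families of varieties.

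\subsubsection{Monodromy of linear systems}
Katzarkov--Pantev--Simpson~\cite{KPS} looked for non-abelian versions of Lefschetz's monodromy theorems and studied dense orbits. Banerjee~\cite{Ban} recently obtained Zariski density and ergodicity results for Lefschetz pencils. Theorem~\ref{intro:main} concerns the smallest orbits instead.

When $D$ is empty and $\Gamma$ has finite index in the mapping class group, Theorem~\ref{intro:main} follows from~\cite{LL}, with a better bound than ours. Finite index is known for plane curves and many toric surfaces by Salter~\cite{Sal}, and for sufficiently ample curves on simply connected surfaces by Banerjee--Salter~\cite{BS}. It fails as soon as $S$ has positive first Betti number. To our knowledge, the finite orbits had not been determined for general $S^\circ$ in any rank $r\geq2$.

We don't find the optimal value of $N(r)$. Ours grows like $\sqrt{(r+1)!}$, while Example~\ref{ex:large-rank} gives a lower bound of order $\sqrt r$.

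\subsection{Structure of the paper}
Section~\ref{sec:background} collects definitions and the results we quote. Section~\ref{sec:examples} contains examples, including the easy direction of Theorem~\ref{intro:main}. Framed surfaces are treated in Section~\ref{sec:framed}, the pencil argument is in Section~\ref{sec:global}, and Theorems~\ref{intro:main} and~\ref{intro:very-general} are proved in Section~\ref{sec:proof}.

\section{Background}\label{sec:background}

\subsection{Linear systems and the monodromy action}
The line bundle $L$ is \emph{$N$-jet ample} if the map
\[
H^0(S,L)\to\bigoplus_i L\otimes\mathcal{O}_S/\mm_{x_i}^{k_i}
\]
is onto whenever the points $x_i$ are distinct and $\sum k_i\leq N+1$. The $d$th power of a very ample line bundle is $d$-jet ample~\cite{BeS}.

We write $\PP=|L|$, and $C_s$ for the curve given by $s\in\PP$. Let $\PP^\circ$ be the Zariski open set of smooth curves transverse to $D$. The punctured curves $C_s^\circ=C_s\setminus D$ form a fibre bundle over $\PP^\circ$. Transport along a path gives a homeomorphism $C_s^\circ\to C_t^\circ$ that commutes, up to homotopy, with the inclusions into $S^\circ$. Transport along loops gives $\Gamma$. The map $\pi_1C_s^\circ\to\pi_1S^\circ$ is onto by the Lefschetz theorem~\cite{GM}.

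We identify conjugacy classes of representations with isomorphism classes of local systems. If $\VV$ is a local system and $Y$ is a connected subsurface, then $\Mon(\VV,Y)$ is the monodromy group of $\VV|_Y$. A finite $\Gamma$-orbit $\Orb$ determines by transport a finite set $\Orb_s$ of local systems on $C_s^\circ$ for every $s\in\PP^\circ$.

\subsection{Recap on framings}
A \emph{one-holed surface} is a compact connected oriented surface $F$ with one boundary component. Its mapping class group is $\Mod(F)$, and $T_c$ is the Dehn twist along $c$. A \emph{standard system} is a family of simple loops $a_1,b_1,\ldots,a_g,b_g$ in the usual position, generating $\pi_1F$ freely. Each pair $(a_i,b_i)$ is a \emph{handle}. A regular neighbourhood of $k$ handles is a one-holed subsurface of genus $k$.

A \emph{framing} $\varphi$ is a homotopy class of nowhere vanishing vector fields. It assigns a winding number $w(c)\in\Z$ to each oriented simple closed curve $c$, and $w(c^{-1})=-w(c)$. The stabilizer of $\varphi$ is denoted by $\Mod(F)[\varphi]$. Since $H^1(F,\partial F)\to H^1(F)$ is an isomorphism, the stabilizer doesn't change if homotopies are required to be constant on $\partial F$.

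\begin{fact}[\cite{HJ,Kaw}]\label{fact:framings}
Let $F$ be a one-holed surface of genus $g$.
\begin{enumerate}
\item Framings form an affine space over $H^1(F,\Z)$. The winding numbers of a standard system are affine coordinates on it.
\item The winding numbers of the oriented boundary curves of a subsurface $Y$ add up to $\pm\chi(Y)$.
\item We have $T_c^n\varphi-\varphi=n\,w(c)\langle\cdot,c\rangle$, for a suitable sign convention on the intersection form.
\item The Arf invariant $\sum_i(w(a_i)+1)(w(b_i)+1)\bmod 2$ is independent of the standard system. If $g\geq2$, then two framings with the same Arf invariant lie in the same $\Mod(F)$-orbit.
\end{enumerate}
\end{fact}

In particular, when $g\geq2$, any framing admits a standard system with prescribed winding numbers on the first $g-1$ handles. The next lemma is a case of the framed change of coordinates principle of Calderon--Salter~\cite{CS}.

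\begin{lem}\label{lem:move}
Let $h\geq1$ and let $(F,\varphi)$ be a framed one-holed surface of genus $g\geq2h+2$. Let $W_1,W_2$ be disjoint one-holed subsurfaces of genus $h$. Let $Y_1,Y_2$ be connected subsurfaces of genus at least $h+1$ with disjoint interiors. Then some $f\in\Mod(F)[\varphi]$ satisfies $f(W_i)\subset Y_i$ for $i=1,2$.
\end{lem}
\begin{proof}
By the remark above, $Y_i$ contains a one-holed subsurface $W_i'$ of genus $h$ such that suitable standard systems of $W_i$ and $W_i'$ have the same winding numbers. Choose one-holed subsurfaces $W_3$ and $W_3'$ of genus $g-2h\geq2$, disjoint from $W_1\cup W_2$ and from $W_1'\cup W_2'$ respectively. They have the same Arf invariant, because that invariant is additive. So they too have standard systems with the same winding numbers. The three homeomorphisms $W_i\to W_i'$ that match these systems extend over the remaining $4$-holed sphere. The extension preserves $\varphi$ by Fact~\ref{fact:framings}(1).
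\end{proof}

\subsection{Milnor fibres}
We fix a point $x\in S^\circ$, coordinates $(u,v)$ centred at $x$, and a local trivialization of $L$. A \emph{ball} is a closed round ball centred at $x$ and contained in $S^\circ$. Any two balls are nested.

\begin{defn}
Suppose that $C_t$ has an isolated singularity at $x$. A \emph{Milnor pair} for $t$ consists of a ball $B$ and a connected open neighbourhood $\Nb\subset\PP$ of $t$ such that:
\begin{itemize}
\item $C_t\cap B$ is smooth away from $x$ and transverse to the boundary of every ball inside $B$;
\item every curve of $\Nb$ is smooth along $\partial B$ and transverse to it.
\end{itemize}
For $s\in\Nb\cap\PP^\circ$, the subsurface $C_s\cap B$ of $C_s^\circ$ is called a \emph{patch} of $t$. If $x$ is an ordinary $m$-fold point of $C_t$, we call it an \emph{$m$-patch}.
\end{defn}

A patch is a copy of the Milnor fibre, so it is connected~\cite{Mil}. An $m$-patch has genus $(m-1)(m-2)/2$ and $m$ boundary components. Let $\Lambda_m\subset\PP$ be the linear subspace of curves of multiplicity at least $m$ at $x$. When $L$ is $m$-jet ample, the curves with an ordinary $m$-fold point form a dense Zariski open subset of $\Lambda_m$.

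\begin{lem}\label{lem:patches}
Any two patches of the same $t$ are related, up to isotopy, by transport along a path in $\PP^\circ$. The same holds for any two $m$-patches.
\end{lem}
\begin{proof}
The patches given by one Milnor pair form a fibre bundle over the connected set $\Nb\cap\PP^\circ$. Given two Milnor pairs with balls $B'\subset B$, take $s$ so close to $t$ that $C_s\cap(B\setminus\Int B')$ is a union of annuli. The two patches on $C_s$ are then isotopic.

Blowing up $x$ separates the branches of an ordinary $m$-fold point. It follows that the first condition in the definition holds, for a small ball, uniformly over any compact set of such curves. So nearby curves with an ordinary $m$-fold point share a Milnor pair. These curves form a connected set, which gives the second claim.
\end{proof}

\begin{thm}[{\cite[Theorem~A]{PCS}}]\label{thm:PCS}
Consider an isolated plane curve singularity, not of type $A_n$ or $D_n$, whose Milnor fibre $F$ has genus at least $5$. The monodromy group of its versal deformation is the stabilizer in $\Mod(F)$ of the framing, relative to $\partial F$, given by the Hamiltonian vector field.
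\end{thm}

\begin{lem}\label{lem:cusp}
Let $M\geq4$ and let $L$ be $2M$-jet ample. There is $s_*\in\Lambda_M$ with the following property. Every patch $F\subset C_s^\circ$ of $s_*$ is one-holed of genus $M(M-1)/2$, and has a framing $\varphi$ such that the elements of $\Mod(F)[\varphi]$, extended by the identity, belong to $\Gamma$.
\end{lem}
\begin{proof}
The germ $f=u^M+v^{M+1}$ is irreducible, with Milnor number $M(M-1)$. Its Jacobian ideal contains $\mm_x^{2M-2}$, so every germ congruent to $f$ modulo $\mm_x^{2M}$ is equivalent to $f$ by finite determinacy~\cite{GLS}. Sections of $L$ with this jet exist, and the sections vanishing to order $2M$ at $x$ have no other common zero. By Bertini's theorem, a general section $s_*$ with this jet defines a curve that is smooth away from $x$ and transverse to $D$.

Over a small contractible neighbourhood of $s_*$, the family is trivial outside a ball. Inside the ball it is a versal deformation, since $H^0(S,L)$ surjects onto the Jacobian algebra. Theorem~\ref{thm:PCS} gives the claim for one patch, and Lemma~\ref{lem:patches} for all of them.
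\end{proof}

\subsection{Three further inputs}
Our base case is the following theorem, which we state for one puncture.

\begin{thm}[{\cite[Theorem~1.2.1]{LL}}]\label{thm:LL}
Let $F$ be a one-holed surface of genus at least $r^2$. If the conjugacy class of $\rho\colon\pi_1F\to\GL_r\C$ has a finite $\Mod(F)$-orbit, then $\rho$ has finite image.
\end{thm}

\begin{fact}\label{fact:Nori}
Let $f\colon X\to Y$ be a dominant morphism of smooth connected complex varieties.
\begin{enumerate}
\item The image of $\pi_1X$ has finite index in $\pi_1Y$.
\item If $f$ is smooth and surjective with connected fibres, then $\pi_1f^{-1}(y)\to\pi_1X\to\pi_1Y$ is exact for general $y$.
\end{enumerate}
Moreover, if $U$ is a non-empty Zariski open subset of a projective space and $\ell$ is a general line, then $\pi_1(\ell\cap U)\to\pi_1U$ is onto.
\end{fact}

The first two statements are in~\cite[Lemma~1.5]{Nori}, and the last one is Zariski's theorem~\cite{GM}.

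Finally, by Jordan's theorem, there is a least integer $J(r)$ such that every finite subgroup of $\GL_r\C$ has a normal abelian subgroup of index at most $J(r)$. One has $J(r)=(r+1)!$ for $r\geq71$~\cite{Col}. Our constants are
\begin{equation}\label{eq:constants}
h=J(r)+r^2,\qquad m=\big\lceil\sqrt{2h+2}\,\big\rceil+2,\qquad N(r)=4m.
\end{equation}
The function $N$ is non-decreasing.

\section{Examples of finite monodromy orbits}\label{sec:examples}

\subsection{Representations coming from the surface}
Representations of $\pi_1S^\circ$ give fixed points of $\Gamma$, and representations with finite image give finite orbits. The next lemma covers both.

\begin{lem}\label{lem:easy}
If $\rho(K)$ is finite, then the $\Gamma$-orbit of $[\rho]$ is finite.
\end{lem}
\begin{proof}
An element of $\Gamma$ commutes with the surjection $\iota\colon\pi_1C^\circ\to\pi_1S^\circ$ up to conjugation. So it is represented by an automorphism $\gamma$ with $\iota\circ\gamma=\iota$. For every $a\in\pi_1C^\circ$, the element $\rho(\gamma(a))$ lies in the finite set $\rho(a)\rho(K)$. Since $\pi_1C^\circ$ is finitely generated, there are finitely many possibilities for $\rho\circ\gamma$.
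\end{proof}

\subsection{Representations of large rank}
The following representation appears in~\cite{LL}.

\begin{ex}\label{ex:large-rank}
Let $C$ be a smooth plane curve of degree $d\geq3$, and let $\pi_1C$ act on the affine space $H_1(C,\C)$ by translations. This gives a linear representation of rank $d^2-3d+3$ whose conjugacy class is fixed by all mapping classes. It has infinite image on $K=\pi_1C$. So any function $N$ as in Theorem~\ref{intro:main} satisfies $N(d^2-3d+3)>d$.
\end{ex}

\section{Finite orbits of framed mapping class groups}\label{sec:framed}

\subsection{Overview}
Throughout this section, $(F,\varphi)$ is a framed one-holed surface. We first show that a single curve with non-zero winding number and finite order image is enough to apply Theorem~\ref{thm:LL}. We then produce such a curve. The section ends with a lemma on finite images for later use.

\subsection{Leaving the framed mapping class group}

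\begin{lem}\label{lem:one-curve}
Suppose that $F$ has genus at least $\max(r^2,2)$ and that the conjugacy class of $\rho\colon\pi_1F\to\GL_r\C$ has a finite $\Mod(F)[\varphi]$-orbit. If $\rho(c)$ has finite order for some non-separating simple closed curve $c$ with $w(c)\neq0$, then $\rho$ has finite image.
\end{lem}
\begin{proof}
Put $H=H^1(F,\Z)$. The Torelli group acts on framings by translations. By Fact~\ref{fact:framings}(2)--(3), a genus one bounding pair map $T_aT_{a'}^{-1}$ translates by $\pm2\langle\cdot,a\rangle$, so all of $2H$ is realized. A mapping class that fixes $\varphi$ modulo $2H$ can therefore be corrected by a Torelli element so as to fix $\varphi$. Hence the image of $\Mod(F)[\varphi]$ has finite index in $\Sp(H)$.

Let $G\subset\Mod(F)$ be the stabilizer of $[\rho]$, and put $G_0=G\cap\Mod(F)[\varphi]$. The image of $G_0$ also has finite index in $\Sp(H)$. Choose $n\geq1$ such that $\rho(c)^n=1$ and $T_c^n$ acts on $H$ like some $f\in G_0$. Then $T_c^n\in G$, and $T_c^nf^{-1}$ is a Torelli element of $G$ that translates by $n\,w(c)\langle\cdot,c\rangle\neq0$.

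The translations realized by Torelli elements of $G$ form a subgroup of $H$ that is invariant under $G_0$. Since $G_0$ acts irreducibly on $H\otimes\Q$, this subgroup contains $kH$ for some $k\geq1$. So the finite index subgroup of $\Mod(F)$ that fixes $\varphi$ modulo $kH$ lies in $G\cdot\Mod(F)[\varphi]$. This set is a finite union of cosets of $G$. Thus $G$ has finite index, and Theorem~\ref{thm:LL} applies.
\end{proof}

\subsection{Twisting along pairs of pants}

\begin{lem}\label{lem:central}
Suppose that $F$ has genus at least $2r^2+1$ and that the conjugacy class of $\rho\colon\pi_1F\to\GL_r\C$ has a finite $\Mod(F)[\varphi]$-orbit. There are a one-holed subsurface $F_2$ of genus $r^2+1$, a non-separating simple loop $c\subset F_2$ with $w(c)=2$, and an integer $k\geq1$ such that $z=\rho(c)^k$ lies both in the centre and in the commutator subgroup of $\rho(\pi_1F_2)$.
\end{lem}
\begin{proof}
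Let $\mathcal{B}$ be the algebra spanned by the image of $\rho$. Pick a standard system and a minimal set of handles whose images generate $\mathcal{B}$. Adding these handles one at a time gives a strictly increasing chain of unital algebras, so there are at most $r^2-1$ of them. Let $F_1$ be a regular neighbourhood of these handles.

The complement of $F_1$ has genus at least $r^2+2$. It therefore contains a one-holed subsurface $F_2$ of genus $r^2+1$ with a standard system, based at a point $o$, all of whose loops have winding number $2$.

Take two loops $c,c'$ of this system from different handles. A regular neighbourhood $P$ of $c\cup c'$ is a pair of pants. Joining its oriented boundary curves $c_1,c_2,c_3$ to $o$ by short arcs gives loops
\[
x_1=c^{\pm1},\qquad x_2=c'^{\,\pm1},\qquad x_3,
\]
whose sum is zero in $H_1(P)$. Put $w_i=w(c_i)$. Then $w_1,w_2\in\{\pm2\}$ and $w_1+w_2+w_3=\pm1$, so no $w_i$ vanishes. The classes of $c_1$ and $c_2$ are independent in $H_1(F)$, so $R=F\setminus\Int P$ is connected.

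For a positive common multiple $n$ of the $w_i$, consider the multitwist
\[
f=T_{c_1}^{n/w_1}\,T_{c_2}^{n/w_2}\,T_{c_3}^{n/w_3},
\]
supported in collars inside $P$. By Fact~\ref{fact:framings}(3), it changes $\varphi$ by $n\langle\cdot,c_1+c_2+c_3\rangle=0$. After replacing $n$ by a multiple, $f$ fixes $[\rho]$.

Take the base point in $R$ and write $\rho\circ f=A\rho A^{-1}$. As $f$ is the identity on $R$, the matrix $A$ commutes with $\rho(\pi_1R)$. This group spans $\mathcal{B}$ because $F_1\subset R$. Hence $\rho\circ f=\rho$.

Let $\delta_i$ be a path that runs in $R$ from the base point to $c_i$ and then follows the short arc to $o$. The multitwist sends $\delta_i$ to $\delta_ix_i^{\epsilon n/w_i}$, where the sign $\epsilon$ doesn't depend on $i$. Applying $\rho\circ f=\rho$ to the loops $\delta_i\delta_j^{-1}$ and moving the base point back to $o$, we get
\begin{equation}\label{eq:common-power}
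\rho(x_1)^{n/w_1}=\rho(x_2)^{n/w_2}=\rho(x_3)^{n/w_3}.
\end{equation}
In particular, $\rho(c)^{n/2}=\rho(c')^{n/2}$.

We may use the same $n$ for all pairs $c,c'$. Since there are at least two handles, all the generators of $\rho(\pi_1F_2)$ have the same $(n/2)$th power $z$, and so $z$ is central. By~\eqref{eq:common-power}, we have $z^{w_i}=\rho(x_i)^n$. Multiplying these three equations shows that $z^{\pm1}$ is trivial in the abelianization of $\rho(\pi_1F_2)$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:framed}
If $F$ has genus at least $2r^2+1$ and the conjugacy class of $\rho\colon\pi_1F\to\GL_r\C$ has a finite $\Mod(F)[\varphi]$-orbit, then $\rho$ has finite image.
\end{thm}
\begin{proof}
Take $F_2$, $c$ and $z$ from Lemma~\ref{lem:central}, and let $V$ be $\C^r$ seen as a $\pi_1F_2$-module. Elements of $\Mod(F_2)[\varphi]$ extend by the identity to elements of $\Mod(F)[\varphi]$, so the class of $V$ has a finite orbit under $\Mod(F_2)[\varphi]$. The same holds for any module canonically attached to $V$.

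Consider first the semisimplification of $V$. On each simple factor, $z$ acts as a scalar of determinant $1$. So $c$ acts with finite order, and the semisimplification has finite image by Lemma~\ref{lem:one-curve}.

Next, let $V_1$ be the socle of $V$, that is, its largest semisimple submodule. Let $V_2\subset V$ be the preimage of the socle of $V/V_1$. The elements of $\pi_1F_2$ that act trivially on both $V_1$ and $V_2/V_1$ form a subgroup of finite index, and their images in $\GL(V_2)$ commute. So the image of $\pi_1F_2$ in $\GL(V_2)$ has a normal abelian subgroup of some finite index $e$. The transfer to this subgroup kills commutators and raises central elements to the power $e$. Hence $z^e$ acts trivially on $V_2$, and Lemma~\ref{lem:one-curve} shows that $V_2$ has finite image.

In particular $V_2$ is semisimple. Thus $V_2=V_1$, which forces $V=V_1$. So $\rho(c)$ has finite order, and Lemma~\ref{lem:one-curve} applied to $F$ finishes the proof.
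\end{proof}

\subsection{Duplicating a finite image}
The pigeonhole and handle slide arguments below follow Dunfield--Thurston's treatment of stable equivalence~\cite{DT}. We need a bound that doesn't depend on the order of the group.

\begin{lem}\label{lem:duplicate}
Let $h$ be as in~\eqref{eq:constants} and suppose that $F$ has genus at least $4h$. If $\rho\colon\pi_1F\to\GL_r\C$ has finite image $Q$, then there are two disjoint one-holed subsurfaces of genus $h$ whose fundamental groups both map onto $Q$.
\end{lem}
\begin{proof}
We start by describing \emph{slides}. Let $\psi$ be a homomorphism defined on $\pi_1F$ with $\psi(a_i)=1$, and let $\beta$ be a word in the other handles. Collapsing $a_i$ gives a surface of genus $g-1$ with two points identified, and $\psi$ factors through its fundamental group. Pushing one of the two points around $\beta$ lifts to a homeomorphism of $F$. So there is a new standard system on which $\psi$ takes the same values, except that $\psi(b_i)$ is multiplied by $\psi(\beta)$.

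Write $J=J(r)$, and let $A\subset Q$ be a normal abelian subgroup of index at most $J$. Since $A$ is diagonalizable, it is generated by $r$ elements. So $Q$ is generated by $h$ elements. Let $\psi\colon\pi_1F\to Q/A$ be the induced surjection.

We claim that if $g\geq2J$, then $\psi$ kills the last handle of some standard system. Fewer than $J$ handles suffice to generate $Q/A$. In the complement of a neighbourhood $F_1$ of these handles, choose a disc with $J$ holes whose inner boundary curves are independent in $H_1(F)$. Let $c_1,\ldots,c_J$ be the usual generators of its fundamental group. Two of the $J+1$ elements $\psi(c_1\cdots c_j)$, $0\leq j\leq J$, are equal. Hence $\psi$ kills some product $c_i\cdots c_j$, which is a non-separating simple closed curve disjoint from $F_1$. Choose a standard system in which this curve is $a_g$ and the first handles fill $F_1$. A slide makes $\psi(b_g)$ trivial, proving the claim.

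The other $g-1$ handles still generate $Q/A$, so we can repeat this. Since $4h\geq2J+r+2h$, we obtain $k=r+2h$ handles that $\rho$ maps into $A$. On the subsurface they span, $\rho$ factors through $H_1\cong\Z^{2k}$ and lifts to a linear map $\Z^{2k}\to\Z^r$. The symplectic group acts transitively on primitive vectors. By induction on the $r$ coordinates, some symplectic basis has its last $k-r$ pairs in the kernel of this map. Every symplectic basis comes from a standard system, so we get $2h$ handles killed by $\rho$.

The remaining handles generate $Q$. Using slides, we put a generating set of $Q$ on the loops $b_i$ of the first $h$ trivial handles, and again on those of the last $h$. Neighbourhoods of these two blocks, pushed off each other, are the required subsurfaces.
\end{proof}

\section{From Milnor fibres to the whole curve}\label{sec:global}

\subsection{Overview}
In this section, $m\geq2$ is an integer and $L$ is $(m+2)$-jet ample. We show that a patch with the largest possible monodromy controls loops far away from it. We use the following notation.

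\begin{center}
\begin{tabular}{l|p{0.68\linewidth}}
Notation & Meaning\\
\hline\hline
$\Lambda_m$ & the curves of multiplicity at least $m$ at $x$\\
\hline
$\Lambda_m^\circ$ & the curves with an ordinary $m$-fold point at $x$ that are smooth elsewhere and transverse to $D$\\
\hline
$\PP_y$ & the hyperplane of curves through a point $y$\\
\hline
$Z$ & the pairs $(y,s)$ with $s\in\Lambda_m^\circ$ and $y\in C_s^\circ\setminus\{x\}$
\end{tabular}
\end{center}

\subsection{Choosing a pencil}

\begin{lem}\label{lem:pencil}
There are a point $y\in S^\circ\setminus\{x\}$, a line $\ell\subset\Lambda_m\cap\PP_y$, and finitely many Milnor pairs $(B_i,\Nb_i)$ of curves with an ordinary $m$-fold or $(m+1)$-fold point at $x$, such that:
\begin{enumerate}
\item the sets $\Nb_i$ cover $\ell$, and $y$ lies in the interior of every $B_i$;
\item the set $\ell^\circ=\ell\cap\Lambda_m^\circ$ is non-empty, and the image of $\pi_1(\{y\}\times\ell^\circ)$ in $\pi_1Z$ is the kernel of $\pi_1Z\to\pi_1S^\circ$.
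\end{enumerate}
\end{lem}
\begin{proof}
The only base point of $\Lambda_m$ is $x$. So $Z$ is Zariski open in the projective bundle over $S^\circ\setminus\{x\}$ with fibres $\Lambda_m\cap\PP_y$. It meets every fibre, by jet ampleness and Bertini's theorem. Removing $x$ doesn't change $\pi_1S^\circ$. By Fact~\ref{fact:Nori}, condition~(2) therefore holds on a dense subset of the variety of pairs $(y,\ell)$. Once the Milnor pairs are fixed, condition~(1) is open. So it is enough to satisfy~(1).

Let $t_0$ and $t_1$ be curves with an ordinary $m$-fold point and an ordinary $(m+1)$-fold point at $x$, respectively. Let $\ell_0$ be the line through them. Every member of $\ell_0$ other than $t_1$ has the same tangent cone as $t_0$. By compactness, $\ell_0$ is covered by finitely many Milnor pairs $(B_i,\Nb_i)$ of the required kind.

Let $y$ tend to $x$ along a real ray in one branch of $C_{t_0}$. On sections $\sigma$ vanishing to order $m$ at $x$, the linear form $\sigma\mapsto\sigma(y)/|y|^m$ tends to the evaluation of the degree $m$ term on a unit tangent vector. This limit is non-zero and vanishes on $t_0$ and $t_1$. Hence $\Lambda_m\cap\PP_y$ converges to a hyperplane of $\Lambda_m$ that contains $\ell_0$. For $y$ close to $x$, it contains a line close to $\ell_0$, and~(1) holds.
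\end{proof}

\subsection{Pushing a point}

\begin{prop}\label{prop:push}
Let $\Orb$ be a finite orbit. Suppose that an integer $q$ satisfies $|\Mon(\VV,Y)|\leq q$ for every $m$-patch or $(m+1)$-patch $Y\subset C_t^\circ$ and every $\VV\in\Orb_t$. Let $F\subset C_s^\circ$ be an $m$-patch and put $E=C_s^\circ\setminus\Int F$. There is a point $o\in\partial F$ with the following property.

If $\VV\in\Orb_s$ satisfies $|\Mon(\VV,F)|=q$, and $\alpha$ is a loop in $E$ based at $o$ that is null-homotopic in $S^\circ$, then the monodromy of $\VV$ along $\alpha$ belongs to $\Mon(\VV,F)$.
\end{prop}
\begin{proof}
The statement is invariant under transport. By Lemma~\ref{lem:patches}, it is enough to prove it for one $m$-patch. Take $y$, $\ell$ and $(B_i,\Nb_i)$ from Lemma~\ref{lem:pencil}, put $\Nb=\bigcup\Nb_i$, and fix $s_0\in\ell^\circ$.

\smallskip
\emph{Step 1: choosing the patch.} A complex algebraic variety is exhausted by compact deformation retracts. Choose such retracts $\ell'\ni s_0$ of $\ell^\circ$ and $C'\ni y$ of $C_{s_0}^\circ\setminus\{x\}$. Then choose such a retract $Z'$ of $Z$ containing $\{y\}\times\ell'$ and $C'\times\{s_0\}$.

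Let $B$ be a ball that misses the projection of $Z'$ to $S$, and is small enough to belong to a Milnor pair for every curve in the projection of $Z'$ to $\Lambda_m^\circ$. Since $y\notin B$, we have $B\subset\Int B_i$ for all $i$. The second projection of $Z'$ has a connected neighbourhood $U\subset\PP$ whose members are smooth outside $\Int B$ and transverse to $\partial B$ and to $D$.

For $t\in U$, put $F_t=C_t\cap B$ and $E_t=C_t^\circ\setminus\Int B$. The surfaces $E_t$ form a fibre bundle $\mathcal{E}\to U$, and $Z'\subset\mathcal{E}$. Choose $s\in\PP_y\cap\PP^\circ$ close to $s_0$, and join it to $s_0$ by a path in $\PP_y\cap U\cap\Nb$. Our $m$-patch is $F=F_s$.

\smallskip
\emph{Step 2: realizing a point push.} Let $\alpha$ be a loop in $E_s$ based at $y$ and null-homotopic in $S^\circ$. Transport it to $E_{s_0}$ along the chosen path, and homotope it into $C'$. By Lemma~\ref{lem:pencil}(2), the result is homotopic in $Z$, hence in $Z'$, to a loop in $\{y\}\times\ell'$.

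It follows that $\alpha$ is homotopic in $\mathcal{E}$ to $\{y\}\times\lambda$, where $\lambda\colon[0,1]\to\PP_y\cap U\cap\Nb$ is a loop based at $s$. As $\PP_y\setminus\PP^\circ$ is a proper algebraic subset of $\PP_y$, we may perturb $\lambda$ to lie in $\PP^\circ$.

For $y'\in E_t$, consider the set of homotopy classes of paths in $E_t$ from $\partial E_t$ to $y'$. These sets form a covering space of $\mathcal{E}$, and $\alpha$ acts on the fibre over $(y,s)$ by $p\mapsto p\alpha$. Homotopic loops act in the same way. Therefore
\begin{equation}\label{eq:push}
\text{transport along $\lambda$, with $y$ held fixed, sends $p$ to $p\alpha$.}
\end{equation}

\smallskip
\emph{Step 3: short paths.} Transport $\VV$ backwards along $\lambda$ to get local systems $\VV_\tau\in\Orb_{\lambda(\tau)}$ with $\VV_1=\VV$. The subsurfaces $F_{\lambda(\tau)}$ are connected, and $\Mon(\VV_\tau,F_{\lambda(\tau)})$ has order $q$ for all $\tau$.

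Let $p,p'$ be paths in $C_{\lambda(\tau)}^\circ$ from $F_{\lambda(\tau)}$ to $y$, and close up $pp'^{-1}$ by a path in $F_{\lambda(\tau)}$. We write $p\sim p'$ if the monodromy of $\VV_\tau$ along this loop belongs to $\Mon(\VV_\tau,F_{\lambda(\tau)})$. This is an equivalence relation, and transport in $\tau$ preserves it.

Call such a path \emph{short} if it lies in $B_i$ for some $i$ with $\lambda(\tau)\in\Nb_i$. Short paths exist for every $\tau$, because the patch $C_{\lambda(\tau)}\cap B_i$ is connected and contains both $F_{\lambda(\tau)}$ and $y$.

Any two short paths are equivalent. Indeed, balls are nested, so both paths lie in one patch $C_{\lambda(\tau)}\cap B_i$. The monodromy group of this patch has order at most $q$ and contains that of $F_{\lambda(\tau)}$. So the two groups are equal.

Over an interval that $\lambda$ maps into a single $\Nb_i$, the patches $C_{\lambda(\tau)}\cap B_i$ form a sub-bundle, and a path inside $B_i$ can be transported inside $B_i$. Subdividing $[0,1]$ into such intervals, we see that transport along $\lambda$ sends a short path to a path equivalent to a short one.

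\smallskip
\emph{Step 4: conclusion.} Choose a short path $p$ in $C_s^\circ$ that lies in $E_s$, for instance the part of any short path after its last visit to $F$. Let $o\in\partial F$ be its starting point. This choice doesn't depend on $\VV$ or $\alpha$. By~\eqref{eq:push} and Step~3, we have $p\alpha\sim p$ for $\VV_1=\VV$. So the monodromy along $p\alpha p^{-1}$ belongs to $\Mon(\VV,F)$. Every loop in the statement is homotopic to one of this form.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Overview}
We now combine Theorem~\ref{thm:framed}, Lemma~\ref{lem:duplicate} and Proposition~\ref{prop:push}. The constants $h$, $m$ and $N(r)=4m$ are those of~\eqref{eq:constants}.

\subsection{The finite orbits}

\begin{thm}\label{thm:main}
If $L$ is $N(r)$-jet ample, then the conjugacy class of $\rho\colon\pi_1C^\circ\to\GL_r\C$ has a finite $\Gamma$-orbit if and only if $\rho(K)$ is finite.
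\end{thm}
\begin{proof}
One direction is Lemma~\ref{lem:easy}. For the other, let $\Orb$ be a finite orbit of rank $r$. Transport preserves $K$, so it is enough to find one $s$ and one $\VV\in\Orb_s$ with finite monodromy on $K$.

\smallskip
\emph{Step 1: bounding the local groups.} Take $s_*$ from Lemma~\ref{lem:cusp} with $M=2m$. Its patches have genus
\[
m(2m-1)\geq2(m-2)^2\geq4h+4>2r^2+1.
\]
If $F\subset C_s^\circ$ is such a patch and $\VV\in\Orb_s$, then $\VV|_F$ has a finite $\Mod(F)[\varphi]$-orbit. So $\Mon(\VV,F)$ is finite by Theorem~\ref{thm:framed}. Put
\[
q=\max_{\VV\in\Orb_s}|\Mon(\VV,F)|.
\]
By Lemma~\ref{lem:patches}, this number doesn't depend on the patch.

Since $s_*\in\Lambda_{m+1}\subset\Lambda_m$, it is a limit of curves with an ordinary $m$-fold point, and also of curves with an ordinary $(m+1)$-fold point. So some $m$-patch and some $(m+1)$-patch are contained in patches of $s_*$. By Lemma~\ref{lem:patches} again, $q$ satisfies the hypothesis of Proposition~\ref{prop:push}.

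\smallskip
\emph{Step 2: choosing the local system.} Fix a patch $F=C_s\cap B$ of $s_*$ that contains an $m$-patch $F'=C_s\cap B'$, with $B'\subset\Int B$. Put $F''=F\setminus\Int F'$. By the maximum principle for $|u|^2+|v|^2$, every component of $F''$ meets $\partial F$. As $\partial F$ is connected, so is $F''$. The genera of $F'$ and $F''$ are
\[
\frac{(m-1)(m-2)}{2}\qquad\text{and}\qquad m(2m-1)-\frac{m(m-1)}{2},
\]
and both are at least $h+1$.

Choose $\VV\in\Orb_s$ with $|\Mon(\VV,F)|=q$. Lemma~\ref{lem:duplicate} gives two disjoint one-holed subsurfaces of $F$ of genus $h$, each with monodromy group of order $q$. By Lemma~\ref{lem:move}, an element of $\Mod(F)[\varphi]$ moves them into $F'$ and $F''$. This element extends to an element of $\Gamma$, so we may replace $\VV$ by its image.

Base all fundamental groups at the point $o\in\partial F'$ given by Proposition~\ref{prop:push}. If $\rho$ is the monodromy representation of $\VV$, we now have
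\[
\rho(\pi_1F')=\rho(\pi_1F'')=\rho(\pi_1F)=:Q,\qquad|Q|=q.
\]

\smallskip
\emph{Step 3: the group $Q$ is normal.} Put $E=C_s^\circ\setminus\Int F'$ and $K_E=\ker(\pi_1E\to\pi_1S^\circ)$. Proposition~\ref{prop:push} gives $\rho(K_E)\subset Q$. Conversely, $F''$ lies in $E$ and in the ball $B$, so $\pi_1F''$ maps into $K_E$. Hence $\rho(K_E)=Q$, and $Q$ is normalized by $\rho(\pi_1E)$.

We have $C_s^\circ=F\cup E$, and $F\cap E=F''$ is connected. By van Kampen's theorem, $\pi_1C_s^\circ$ is generated by $\pi_1F$ and $\pi_1E$. So $Q$ is normal in the image of $\rho$.

Finally, every element of $\pi_1C_s^\circ$ is a product $ab$, where $a$ lies in the normal closure of $\pi_1F$ and $b$ comes from $\pi_1E$. We have $a\in K$ and $\rho(a)\in Q$. If $ab\in K$, then $b$ comes from $K_E$, so $\rho(b)\in Q$ as well. We conclude that $\rho(K)=Q$.
\end{proof}

\subsection{Very general curves}
Let $k\subset\C$ be a countable algebraically closed field over which $S$, $D$ and $L$ are defined. We call $s\in\PP$ \emph{very general} if it lies on no proper subvariety defined over $k$. A local system on $C_s^\circ$ is \emph{of geometric origin} if its restriction to a dense Zariski open set $U$ is a direct summand of $R^if_*\C$ for a smooth proper morphism $f\colon Y\to U$. We write $\mathcal{A}_n[l]$ for the quotient of the Siegel upper half-space by the principal congruence subgroup of level $l$ in $\Sp_{2n}\Z$.

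\begin{thm}\label{thm:very-general}
Let $L$ be $N(r)$-jet ample and let $C=C_s$ be very general.
\begin{enumerate}
\item Every local system of geometric origin and of rank at most $r$ on $C^\circ$ has finite monodromy on $K$.
\item If $\pi_1S^\circ$ is finite, then every abelian scheme over $C^\circ$ of relative dimension at most $r/2$ is isotrivial.
\item If $D$ is empty, $2n\leq r$ and $l\geq3$, then every morphism $C\to\mathcal{A}_n[l]$ extends to $S$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $\VV$, $U$ and $f$ be as in the definition. They involve finitely many equations, so $U$ and $f$ spread out over a smooth connected $k$-variety $T$ with a morphism to $\PP^\circ$. This morphism is dominant because $s$ is very general. After shrinking $T$, the family of open curves is a topological fibre bundle and the extension of $f$ is smooth and proper.

The group $\pi_1T(\C)$ fixes the class of $R^if_*\C$, so it permutes the finitely many classes of its direct summands. Since $\pi_1U\to\pi_1C^\circ$ is onto, $\VV$ is determined by its restriction to $U$, and so it has a finite orbit under $\pi_1T(\C)$. By Fact~\ref{fact:Nori}(1), its $\Gamma$-orbit is finite, and Theorem~\ref{thm:main} applies.

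(2) By~(1), the first cohomology of the fibres has finite monodromy. The theorem of the fixed part~\cite{Sch}, applied on a finite cover, shows that the period map is constant.

(3) The morphism gives an abelian scheme over $C$, and thus a polarized integral variation of Hodge structures $\VV$ of weight one. The congruence subgroup of level $l$ is torsion-free, so $K$ acts trivially by~(1). The local system, its lattice and its symplectic form therefore extend to $S$.

By~\cite[Proposition~1.13]{Del}, the complex variation on $C$ decomposes as $\bigoplus\VV_i\otimes W_i$. Here the $W_i$ are constant Hodge structures, and each $\VV_i$ is an irreducible local system carrying a polarizable complex variation, unique up to shift. By~\cite[Corollary~4.3]{Sim}, a local system on a smooth projective variety underlies such a variation if its pullback does, along a morphism of smooth projective varieties that is onto on fundamental groups. So each $\VV_i$ underlies a variation on $S$, and the Hodge decomposition of $\VV$ extends to $S$.

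The real structure and the symplectic form are flat tensors that are compatible with this decomposition along $C$. By the theorem of the fixed part, they are compatible with it everywhere. The Hodge form is then non-degenerate on each Hodge summand, so it stays positive by continuity. We obtain a holomorphic period map $S\to\mathcal{A}_n[l]$ that extends the given morphism. It is algebraic because $S$ is projective.
\end{proof}

\end{document}
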